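\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Tr}{\mathcal{T}}
\newcommand{\df}[1]{\langle #1\rangle}
\newcommand{\step}[1]{\par\smallskip\noindent\fbox{#1}\ }

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}

\title{Most Seifert manifold groups are Garside groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the Garside groups among all $3$-manifold groups. A non-trivial finitely generated $3$-manifold group is Garside exactly when it is torsion-free, has a non-trivial center, and is neither the group of a closed Nil manifold nor one of five flat manifold groups. This extends a theorem of Haladjian on link groups. The main step is to show that every torsion-free central extension of a hyperbolic group by $\Z$ is a Garside group. The same method shows that finite index subgroups of irreducible spherical Artin groups, and in particular pure braid groups, are Garside groups.
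\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

The complement of the trefoil knot is a Seifert fiber space, and its fundamental group $B_3$ is one of the first examples of a Garside group. In this article we find all the $3$-manifolds whose fundamental group is Garside.

Garside groups were introduced in \cite{DP,Deh}. They are finitely generated, torsion-free and biautomatic, and every non-trivial one has a non-trivial center. Burde and Murasugi \cite{BM} listed the links whose group has a non-trivial center. Haladjian \cite{Hal} identified the $J$-braid groups with the groups of some of these links, the torus necklaces, and then compared all these link groups with circular groups. He obtained the following:

\begin{theorem}[{\cite[Corollary 1.9]{Hal}}]\label{Haladjian}
The Garside groups among link groups are exactly those with a non-trivial center.
\end{theorem}

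Two other works are close to this statement. Picantin \cite{Pic} showed that certain cyclic amalgams and HNN extensions of Garside groups are Garside, and deduced the analogue of Theorem \ref{Haladjian} for non-cyclic one-relator groups. These operations are suited to Seifert manifolds with boundary. For closed manifolds, Haettel and Huang \cite{HH2} proved that $\pi_1(S\times S^1)$ is Garside for every closed surface $S$ other than the projective plane. We settle the general case. Manifolds are connected, but need not be compact or orientable. The closed flat $3$-manifolds are named as in \cite{Wolf} (see Table \ref{Flat}).

\begin{theorem}[Section \ref{Sec3M}]\label{Main3M}
Let $G$ be a non-trivial finitely generated $3$-manifold group. Then $G$ is a Garside group if and only if the following conditions hold:\\
(i) The group $G$ is torsion-free and has a non-trivial center.\\
(ii) The group $G$ is not the fundamental group of a closed Nil manifold, nor of a closed flat manifold of type $\mathcal G_2$, $\mathcal G_4$, $\mathcal G_5$, $\mathcal B_3$ or $\mathcal B_4$.
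\end{theorem}

Over a hyperbolic base orbifold there is thus no restriction on the Seifert invariants. For instance, the group of the Brieskorn homology sphere $\Sigma(2,3,7)$ is a perfect Garside group. The heart of Theorem \ref{Main3M} is not specific to dimension three:

\begin{theorem}[Section \ref{SecProofs}]\label{MainHyp}
A central extension of a hyperbolic group by $\Z$ is a Garside group if and only if it is torsion-free. In particular, $H\times\Z$ is Garside for every torsion-free hyperbolic group $H$.
\end{theorem}

In \cite{HH2}, the group $H\times \Z$ is shown to be Garside when $H$ has a presentation of a special kind, such as a systolic restricted presentation.

Our proof first makes the group \emph{weakly Garside}, that is, a vertex group of a Garside groupoid with finitely many objects \cite{Bes,Kra}. It then reduces the number of objects to one. This second step also applies to groups already known to be weakly Garside:

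\begin{theorem}[Theorem \ref{General}]\label{MainWeak}
Let $G$ be a homogeneous weakly Garside group with an infinite cyclic central subgroup $Z$ such that $G/Z$ is acylindrically hyperbolic. Then $G$ is a Garside group.
\end{theorem}

\begin{corollary}[Section \ref{SecProofs}]\label{Braids}
Every finite index subgroup of an irreducible Artin group of spherical type is a Garside group. In particular, pure braid groups are Garside groups, and so is the braid group of every irreducible complex reflection group other than $G_{31}$.
\end{corollary}

To our knowledge this was open for pure braid groups on at least four strands (see \cite{EK}). For the complex braid groups $B(de,e,n)$ with $d,e\geq2$ and $n\geq 3$, the structures of \cite{CLL} have infinitely many simple elements. We do not decide the case of $G_{31}$. Our Garside monoids are not explicit and, unlike \cite{Hal}, we do not keep track of meridians or braid reflections.

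Section \ref{SecGerms} shows that a Garside groupoid can be reduced to one object once it has enough loops which are far from each other. Section \ref{SecModels} obtains lattices by completing posets. Section \ref{SecCone} builds a poset whose completion has the required loops. Section \ref{SecAppl} contains the classification.

\section{Definitions and results about Garside germs}\label{SecGerms}

\subsection{Lattices and germs}
A \emph{Garside monoid} is a cancellative atomic monoid in which left and right divisibility are lattice orders, together with an element $\Delta$ whose left and right divisors coincide, are finite in number and generate the monoid. A \emph{Garside group} is the group of fractions of such a monoid. A Garside monoid or category is \emph{homogeneous} if it has an additive integer length which is positive on non-trivial elements. We follow the lattice point of view of \cite{Kra,HH1}.

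\begin{definition}
Let $z$ be a central element of a group $G$. A \textbf{$(G,z)$-lattice} is a lattice $L$ with finite intervals, on which $G$ acts freely by automorphisms with finitely many orbits, such that for all $p,p'\in L$ we have $p<zp$, and $p'\leq z^kp$ for some $k$.
\end{definition}

If $p'$ covers $p$, then $p'\leq zp$. Indeed, if $k$ is minimal with $p'\leq z^kp$, then $p<p\vee z^{1-k}p'\leq p'\wedge zp$.

We only use the following property of a homogeneous weakly Garside group $G$ (see \cite{Bes,HH1}; the number of simple morphisms is assumed to be finite). The morphisms of the groupoid which start at the base object form a $(G,z_0)$-lattice, where $z_0$ is a power of $\Delta$. The length $\ell$ is strictly increasing on this lattice, and $\ell(gp)=\ell(g)+\ell(p)$.

\begin{definition}
A \textbf{germ} consists of a finite connected directed graph with edge set $E$, an involution $e\mapsto\bar e$ of $E$ exchanging source and target, and a set $\Tr$ of closed paths $(a,b,c)$ of length three which is stable under cyclic permutation. The vertices are called \emph{objects} and the elements of $\Tr$ \emph{triangles}. We write $a<\bar c$ when $(a,b,c)\in\Tr$ for some $b$, and we require:\\
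(G1) If $(a,b,c),(a,b,c')\in\Tr$, then $c=c'$.\\
(G2) If $(a,b,\bar e),(e,c,d)\in\Tr$, there is $f$ with $(b,c,\bar f),(a,f,d)\in\Tr$.\\
(G3) The relation $<$ is a strict order, and if $a,b\leq c,d$ there is $m$ with $a,b\leq m\leq c,d$.

The \textbf{groupoid} of the germ is generated by $E$ and a loop $\Delta$ at each object, with relations $e\bar e=\Delta$ for $e\in E$ and $abc=\Delta$ for $(a,b,c)\in\Tr$. Any of its vertex groups is the \textbf{group} of the germ.
\end{definition}

Note that $e\Delta=e\bar ee=\Delta e$. The second part of (G3) is automatic unless $a,c,b,d$ form a $4$-cycle in the comparability graph of $(E,<)$.

\begin{proposition}\label{OneObject}
The group of a germ with one object is a Garside group.
\end{proposition}

\begin{proof}
We use the standard criterion of \cite{DDM} and \cite[Chapters V and VI]{Book}. Let $S$ be a finite set with a unital, associative and cancellative partial product, for which left and right divisibility are lattice orders with the same maximum $\Delta$. Then the monoid presented by $S$ is a Garside monoid.

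Take $S=E\sqcup\{1,\Delta\}$, the non-trivial products being $e\cdot\bar e=\Delta$, and $a\cdot b=\bar c$ for $(a,b,c)\in\Tr$. This product is well defined and cancellative by (G1) and the strictness of $<$. It is associative by (G2) and the cyclic invariance of $\Tr$. Left divisibility is a lattice order by (G3), and the involution turns it into the reverse of right divisibility.
\end{proof}

A $(G,z)$-lattice $L$ defines a germ. The objects are the $G$-orbits in $L$. The edges are the orbits $[p:p']$ of pairs with $p<p'<zp$, and $\overline{[p:p']}=[p':zp]$. The triangles are the triples $([p:p'],[p':p''],[p'':zp])$ with $p<p'<p''<zp$. The poset of edges starting at $Gp$ is the open interval $(p,zp)$, and the axioms are immediate.

\begin{lemma}\label{GroupOfLattice}
The group of this germ is $G$.
\end{lemma}

\begin{proof}
Set $[p:p]=1$ and $[p:zp]=\Delta$. For $p\leq p'$, consider the chains $p=p_0\leq\dots\leq p_k=p'$ with $p_{i+1}\leq zp_i$. Maximal chains are examples. We claim that $[p_0:p_1]\cdots[p_{k-1}:p_k]$ does not depend on the chain, and argue by induction on the size of $[p,p']$. Let two chains have first steps $p_1,p_1'>p$, and set $u=p_1\vee p_1'\leq zp\wedge p'$. By induction we may assume that both continue to $u$ and agree from there on. Both products then begin with $[p:u]$, which proves the claim.

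Denote this product by $[p:p']$. Since $L$ is directed, $[p:p']=[p:u][p':u]^{-1}$, for $u\geq p,p'$, is well defined for all pairs. We get a functor from the groupoid $(L\times L)/G$ to the groupoid of the germ, which is inverse to the evident one. The vertex groups of $(L\times L)/G$ are isomorphic to $G$.
\end{proof}

\subsection{Reducing the number of objects}
The \emph{link} of a germ is the comparability graph of $(E,<)$. In this subsection, distances are measured in the link. An \emph{atom} is a minimal element of $E$. Equivalently, $a$ is an atom if $\bar a$ occurs in no triangle, and then $\bar a$ is maximal.

\begin{definition}
A set $\Theta$ of atoms which are loops at the same object is \textbf{sparse} if the $2|\Theta|$ elements $a,\bar a$ with $a\in\Theta$ are distinct and pairwise at distance at least $4$. From now on we set $r=2\cdot37^2=2738$.
\end{definition}

This subsection is devoted to the following criterion:

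\begin{theorem}\label{Sparse}
If a germ has a sparse set with $r$ elements, its group is a Garside group.
\end{theorem}

We use two operations. The first is a Tietze transformation, and the second is modelled on Stallings folds.

\begin{lemma}\label{Triangle}
Let $a,b$ be atoms which are loops at an object $q$. Assume that $a,\bar a,b,\bar b$ are distinct and that $\bar a$ and $b$ are at distance at least $4$. Adding two loops $c,\bar c$ at $q$, and the triangle $(a,b,c)$ with its cyclic permutations, gives a germ with the same group. We denote the new atom $c$ by $a*b$.
\end{lemma}

\begin{proof}
The new relations in the order are
\begin{equation}\label{NewEdges}
b<\bar a,\qquad a<\bar c,\qquad c<\bar b.
\end{equation}
The elements $\bar a,\bar b,\bar c$ still occur in no triangle. Hence the new triangle plays no role in (G2), and each new relation goes from a minimal to a maximal element, so that $<$ remains an order. The distance assumption gives (G1) and shows that the link has no new $4$-cycle, which gives (G3). In the groupoid, the new relations only express $c$ and $\bar c$ in terms of $a,b$ and $\Delta$.
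\end{proof}

\begin{lemma}\label{Fold}
Let $a,e$ be atoms starting at $q$, at distance at least $5$. Assume that $a\neq\bar a$ is a loop and that $e$ ends at an object $p\neq q$. Identifying $p$ with $q$, $e$ with $a$ and $\bar e$ with $\bar a$ gives a germ with the same group.
\end{lemma}

\begin{proof}
The new triangles are the images of the old ones. Write $\sim$ for the identification, and recall that $\bar a$ and $\bar e$ occur in no triangle.

Let $(u,v,w),(u',v',w')$ be old triangles with $u\sim u'$ and $v\sim v'$. The edges $v,v'$ have the same source, whereas $a,e$ have different targets. Thus $u=u'$. Then $v,v'<\bar u$, so $\{v,v'\}\neq\{a,e\}$ and $v=v'$. This gives (G1). If $f\sim f'$ and both $f$ and $\overline{f'}$ occur in old triangles, then $f=f'$. This gives (G2).

We identify two minimal elements, and two maximal elements, so $<$ remains a strict order. Identifying $a$ with $e$ creates no $4$-cycle in the link, by the distance assumption. Identifying $\bar a$ with $\bar e$ then creates no cycle, since these edges have different sources and so lie in different components of the link. This gives (G3).

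The new groupoid is obtained by collapsing the isomorphism $a^{-1}e$ between two distinct objects. This does not change the vertex group.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Sparse}]
Let $\Theta$ be a sparse set of $r$ loops at $q$. By Proposition \ref{OneObject} and induction, it suffices to remove one object, when there are several, while keeping the group and a sparse set of size $r$.

If $f=b\cdot c$ with $b,c,f\in E$, then $b$ and $c$ have fewer elements below them than $f$ has. For $c$ this follows from the injection $u\mapsto b\cdot u$, which misses $b$. So every edge is a product of atoms, and some atom $e$ goes from $q$ to another object. It remains an atom when Lemma \ref{Triangle} is applied. Call the vertices and edges of the present link \emph{old}.

\step{Level $1$:} Write $\Theta=U\sqcup V$ with $|U|=|V|=37^2$. Identify $U$ with the points and $V$ with the non-vertical lines of the plane $\mathbb F_{37}^2$. For each of the $37^3$ incident pairs $(a,b)\in U\times V$ in turn, add the atom $a*b$.

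We check that $\bar a$ and $b$ are at distance at least $4$ just before this addition. A simple path of length at most $3$ between them avoids the new vertices, which are leaves by \eqref{NewEdges}. It uses no old edge, because a maximal run of old edges would join two elements of $\Theta\cup\bar\Theta$. So it would give a $4$-cycle in the incidence graph, and there is none.

\step{Levels $k=2,\dots,5$:} Group the atoms of level $k-1$ into disjoint pairs $(c,c')$, leaving at most one aside, and add the atoms $c*c'$. They form level $k$.

By \eqref{NewEdges} and induction, once level $k$ is built, its atoms and their images under the involution are the free ends of hanging paths of length $k$. Each of these paths starts at an old vertex, its other vertices are new and have no neighbour outside it, and the paths share no new vertex. For $k\geq3$, the distance from $\bar c$ to $c'$ before adding $c*c'$ is therefore at least $2(k-1)\geq4$. For $k=2$, the leaves $\bar c$ and $c'$ hang from a vertex of $U$ and a vertex of $\bar V$, which are distinct and not adjacent. So Lemma \ref{Triangle} always applies.

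\step{Folding:} There are $\lfloor37^3/16\rfloor=3165>r$ atoms of level $5$. Each is at distance at least $5$ from $e$. Apply Lemma \ref{Fold} to $e$ and one of them. The others keep their hanging paths, so they form a sparse set in the new germ.
\end{proof}

\section{Completions of posets}\label{SecModels}

In this section, $G$ is a torsion-free group, $z$ is a central element and $H=G/\langle z\rangle$.

\begin{definition}
A \textbf{model} is a poset $P$, on which $G$ acts freely by automorphisms with finitely many orbits, together with a \emph{height} $h\colon P\to\R$ such that:\\
(M1) For all $x,y\in P$ we have $x<zx$, $h(zx)=h(x)+1$, and $x\leq z^ky$ for some $k$.\\
(M2) The order is generated by finitely many $G$-orbits of pairs $x\to y$, called \emph{arrows}, whose \emph{costs} $h(y)-h(x)$ have a positive lower bound.
\end{definition}

The following quantities depend only on the images of their arguments in $X=P/\langle z\rangle$:
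\begin{gather*}
\rho(x,y)=\min\{h(z^ky)-h(x)\mid x\leq z^ky\},\qquad d(x,y)=\rho(x,y)+\rho(y,x),\\
\df{x,o,y}=\rho(x,o)+\rho(o,y)-\rho(x,y).
\end{gather*}
We use the same letter for an element of $P$ and its image in $X$. The function $\rho$ is non-negative and satisfies the triangle inequality, and
\[x\leq y\iff h(y)-h(x)\geq\rho(x,y).\]
The heights cancel in $d$ and in $\df{\cdot,\cdot,\cdot}$, so these are $G$-invariant and take values in the non-negative integers. The function $d$ is a metric on $X$, and $\df{\cdot,\cdot,\cdot}$ is $1$-Lipschitz in each variable.

A \emph{path} is a sequence of consecutive arrows, and its cost is the sum of their costs. A path from $x$ to some $z^ky$ is a \emph{tight path from $x$ to $y$} if its cost is $\rho(x,y)$. Thus $\df{x,o,y}=0$ if and only if such a path passes through $o\in X$. If $x\leq y$ in $P$, all its vertices lie in $[x,y]$.

The arrows make $X$ a connected locally finite graph, quasi-isometric to $H$. As $d$ is bounded on arrows, (M2) shows that $\rho$, $d$ and the graph metric agree up to multiplicative constants. Hence the paths from $x$ to $y$ of cost at most $\rho(x,y)+K$ are quasi-geodesics of $X$, with constants depending only on $K$ and the model.

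We consider two conditions:\\
(A) For every $K$ there is $R$ such that, if $\df{x,o,y}\leq K$, some tight path from $x$ to $y$ passes within distance $R$ of $o$.\\
(B) There is $C\geq1$ such that any $x,y\in X$ are joined by a sequence with steps of length at most $C$, whose terms $w$ satisfy $\min(\df{v,w,x},\df{v,w,y})\leq C$ for all $v\in X$.

Let $\widehat P$ be the Dedekind--MacNeille completion of $P$ with its maximum and minimum removed. It is a lattice containing $P$. Each of its elements is the join of the non-empty set of elements of $P$ below it, and the meet of the non-empty set of those above it. The next result is an ordered analogue of Lang's theorem on injective hulls of hyperbolic groups \cite{Lang}, with (A) playing the role of his stability of intervals.

\begin{proposition}\label{Completion}
If a model $P$ satisfies (A) and (B), then $\widehat P$ is a $(G,z)$-lattice.
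\end{proposition}

\begin{proof}
We first show that there is an integer $K$ such that every $p\in\widehat P$ lies in an interval $[z^{-K}o,o]$ with $o\in P$. Among the elements of $P$ above $p$, choose $o$ whose height is within $1$ of the infimum. Let $y\in P$ with $y\geq p$. The function
\[f(w)=\big(h(o)-\rho(w,o)\big)-\big(h(y)-\rho(w,y)\big)\]
is $1$-Lipschitz on $X$, and $f(y)\leq1$. It suffices to bound $f(o)$ by a uniform $K$, since this means $z^{-K}o\leq y$.

If $f(o)>1$, the sequence from $o$ to $y$ given by (B) has a term $w$ with $|f(w)|\leq C$. Every $v\in P$ below $p$ is below $o$ and $y$, so (B) gives
\[h(v)+\rho(v,w)\leq C+\max\big(h(o)-\rho(w,o),\,h(y)-\rho(w,y)\big)\leq h(o)-\rho(w,o)+2C.\]
Thus some lift of $w$ of height at most $h(o)-\rho(w,o)+2C+1$ is above $p$. The choice of $o$ forces $\rho(w,o)\leq2C+2$, and $f(o)\leq C+d(o,w)$ is uniformly bounded.

\step{Intervals are finite:} It is enough to treat $[z^{-k}o,o]$ with $o\in P$ and $k\geq 0$. Set $V=\{y\in P\mid y\geq z^{-k}o\}$ and $V_x=\{y\in V\mid y\geq x\}$. An element $p$ of the interval is determined by the intersection of the sets $V_x$ with $x\in P$, $x\leq p$. So we show that the $V_x$ with $x\leq o$ are finite in number.

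Let $y\in V_x$, and let $x'\geq x$ be maximal in $P$ subject to $x'\leq o$ and $x'\leq y$. If $x'\neq o$, there is an arrow $x'\to x''$ with $x''\leq o$ and $x''\not\leq y$. Then
\[\rho(x'',y)>h(y)-h(x'')\geq\rho(x'',o)+\rho(o,y)-k.\]
In all cases, $\df{x',o,y}$ is therefore bounded in terms of $k$. By (A), a tight path from $x'$ to $y$ has a vertex $m$ with $d(m,o)\leq R$, where $R$ depends only on $k$. We have $x\leq m\leq y$ and $h(m)=h(x')+\rho(x',m)\leq h(o)+R$.

Hence $V_x$ is a union of sets $V_m$ with $d(m,o)\leq R$ and $h(m)\leq h(o)+R$. All but finitely many such $m$ lie below $z^{-k}o$ and have $V_m=V$. This proves the claim.

\step{Conclusion:} It follows that $\widehat P$ has finitely many orbits. The stabiliser of $p$ acts freely on the finite non-empty set $P\cap[p,z^Kp]$. It is thus finite, hence trivial. The remaining axioms follow from (M1).
\end{proof}

\begin{lemma}\label{AB}
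A model $P$ satisfies (A) and (B) if $H$ is hyperbolic, or if $P$ is a lattice. In the second case, we also have for all $x,o,y\in P$:\\
(i) The elements $x\wedge y$ and $x\vee y$ lie on $d$-geodesics of $X$ from $x$ to $y$.\\
(ii) There is $m$ with $\df{x,m,y}=\df{x,m,o}=\df{o,m,y}=0$ and $d(o,m)=\df{x,o,y}$.
\end{lemma}

\begin{proof}
If $H$ is hyperbolic, (A) follows from the Morse lemma. For (B), take a geodesic of the graph $X$ from $x$ to $y$. By slimness, each of its vertices is close to a tight path from $v$ to $x$ or from $v$ to $y$.

Let $P$ be a lattice. Let $a$ be maximal with $z^ax\leq y$ and $b$ minimal with $y\leq z^bx$, so that $d(x,y)=b-a$. The elements $w_k=z^kx\wedge y$ satisfy $w_k\leq w_{k+1}\leq zw_k$. They equal $z^kx$ for $k\leq a$ and $y$ for $k\geq b$. So they form a geodesic, which proves (i) for meets. Joins are dual. Given $v\in X$, take its highest lift below $w_k$. Then $zv\not\leq z^kx$ or $zv\not\leq y$, which gives $\df{v,w_k,x}=0$ or $\df{v,w_k,y}=0$. This proves (B).

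For (ii), choose lifts $x\leq o\leq y$, each being the lowest one above the previous one. Set $k=\df{x,o,y}$ and $m=x\vee z^{-k}o$. Then $z^{-k}y$ is the lowest lift of $y$ above $x$. As $m$ is above $x$ and $z^{-k}o$, and below $o$ and $z^{-k}y$, the three brackets vanish. The last equality follows from the identity
\begin{equation}\label{Identity}
d(o,m)+\df{x,m,y}=\df{x,o,y}+\df{x,m,o}+\df{o,m,y},
\end{equation}
which holds in every model. Finally, (ii) implies (A).
\end{proof}

\section{Lattices with sparse sets}\label{SecCone}

The goal of this section is to prove the following:

\begin{theorem}\label{General}
Let $G$ be a torsion-free group with an infinite cyclic central subgroup $Z$. Assume that one of the following holds:\\
(I) The group $G/Z$ is non-elementary hyperbolic.\\
(II) The group $G$ is homogeneous weakly Garside and $G/Z$ is acylindrically hyperbolic.\\
Then $G$ is a Garside group.
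\end{theorem}

\subsection{A first model and its projections}
In both cases $G/Z$ is acylindrically hyperbolic, so it has a finite center and a maximal finite normal subgroup \cite{Osin,DGO}. The preimage of the latter in $G$ is torsion-free and virtually cyclic, hence cyclic. It is normal and contains $Z$, hence it is central. So it is the center $\langle z\rangle$ of $G$. The group $H=G/\langle z\rangle$ is finitely generated, acylindrically hyperbolic and has no non-trivial finite normal subgroup. It is hyperbolic in case (I).

By \cite[Theorem 6.14]{DGO}, $H$ contains a hyperbolically embedded free subgroup $F_0$ with a basis $\alpha_1,\dots,\alpha_r,\beta,\gamma$. We use three properties of such a subgroup:\\
$\bullet$ The group $F_0\cap gF_0g^{-1}$ is finite for $g\in H\setminus F_0$ \cite[Proposition 4.33]{DGO}.\\
$\bullet$ Quasi-geodesics of $H$ with endpoints in $F_0$ stay at a distance from $F_0$ which is bounded in terms of their constants \cite[Theorem 2]{Sis}. In particular, $F_0$ is undistorted.\\
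$\bullet$ Homogeneous quasimorphisms of $F_0$ extend to homogeneous quasimorphisms of $H$ \cite[Theorem 1.4]{HO}.

We lift $F_0$ to a subgroup of $G$.

\begin{lemma}\label{FirstModel}
Up to replacing $z$ by $z^{-1}$, there are a model $(P_0,h)$, a point $x_0\in P_0$ and a homogeneous quasimorphism $\varphi$ of $G$ such that:\\
(i) We have $h(gx_0)=\varphi(g)$, and $h(gx)-h(x)-\varphi(g)$ is bounded on $G\times P_0$.\\
(ii) On $F_0\times\langle z\rangle$, the map $\varphi$ is a homomorphism. The numbers $\varphi(\alpha_i)$ and $\varphi(\beta)$ are rational, and $\varphi(\gamma)$ is irrational.\\
(iii) In case (II), $P_0$ is a lattice.
\end{lemma}

\begin{proof}
Extend the exponent sum of $\gamma$ from $F_0$ to $H$, and let $\psi$ be its pullback to $G$.

In case (I), the extension $G\to H$ is defined by a bounded cocycle \cite{NR}. So $G$ has a homogeneous quasimorphism $\varphi_0$ with $\varphi_0(z)=1$. Subtracting the pullback of an extension of $\varphi_0|_{F_0}$ to $H$, we may assume that $\varphi_0$ vanishes on $F_0$. Take $P_0=G$, $x_0=1$ and $h=\varphi=\varphi_0+\sqrt2\,\psi$. The arrows are $g\to gz$ and $g\to gsz^k$, where $s$ runs over a finite symmetric generating set and $k$ is a fixed large integer.

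In case (II), start from a $(G,z_0)$-lattice $L$ with its length $\ell$. We may assume that $z_0=z^k$ with $k\geq1$. The set $P_0=\{p\in L\mid p\leq zp\}$ is a $G$-invariant sublattice, and it contains $p\wedge zp\wedge\dots\wedge z^{k-1}p$ for all $p\in L$. So it is a $(G,z)$-lattice. We take its covering pairs as arrows. They form finitely many orbits. Let $x_0,x_1,\dots$ represent the orbits in $P_0$, and set
\[\varphi=\ell/\ell(z)+\varepsilon\psi,\qquad h(gx_j)=\varphi(g)+(\ell(x_j)-\ell(x_0))/\ell(z).\]
Every arrow has cost at least $1/\ell(z)-O(\varepsilon)$, so any small irrational $\varepsilon>0$ is suitable.
\end{proof}

\begin{notation}
The index $0$ in $X_0$, $\rho_0$, $d_0$ and $\df{\cdot,\cdot,\cdot}_0$ refers to $P_0$. The constants implicit in $O(\cdot)$ depend only on the data chosen so far. We identify $T_0=F_0x_0\subset X_0$ with the vertex set of the Cayley tree of $F_0$. The tree metric is bi-Lipschitz equivalent to $d_0$.
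\end{notation}

The first two properties of $F_0$ have the following standard consequences:\\
(T1) A quasi-geodesic of $X_0$ with endpoints $u,v\in T_0$ is at bounded Hausdorff distance from the tree segment $[u,v]$, the bound depending on its constants. In particular, $\df{u,m,v}_0=O(1)$ for $m\in[u,v]$.\\
(T2) For every $R$, the set of points of $T_0$ within distance $R$ of $gT_0$ has diameter bounded independently of $g\notin F_0\times\langle z\rangle$.

In case (II), the next lemma is a variant of the theorem of Calvez and Wiest that Morse elements of Garside groups are strongly contracting \cite{CW2}.

\begin{lemma}\label{Projection}
There is $C$ such that every subtree $T$ of $T_0$ admits a map $\pi\colon X_0\to T$ with the following properties:\\
(i) For $x\in X_0$ and $t\in T$, we have $\df{x,\pi x,t}_0\leq C$ and $\df{t,\pi x,x}_0\leq C$.\\
(ii) If $d_0(\pi x,\pi y)\geq C$, then $\rho_0(x,y)\geq\rho_0(x,\pi x)+\rho_0(\pi x,\pi y)+\rho_0(\pi y,y)-C$.
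\end{lemma}

\begin{proof}
In case (I), the graph $X_0$ is hyperbolic and the subtrees are uniformly quasi-convex. Let $\pi$ be a nearest point projection. Geodesics from $x$ to $T$ pass close to $\pi x$. If $\pi x$ and $\pi y$ are far apart, geodesics from $x$ to $y$ pass close to $\pi x$ and then to $\pi y$. The same then holds for tight paths, which gives (i) and (ii). We now treat case (II).

\step{Two projections:} Let $\widetilde T$ be the preimage of $T$ in $P_0$. Among the elements of $\widetilde T$ above $x$, choose $\pi^+x$ whose height is within $1$ of the infimum. Given $t\in T$, take its lowest lift above $x$ and set $w=t\wedge\pi^+x$. Then $\df{x,w,t}_0=0$. By Lemma \ref{AB} (i) and (T1), $w$ is within $O(1)$ of $T$, so some element of $\widetilde T$ above $w$ has height $h(w)+O(1)$. Thus $h(w)\geq h(\pi^+x)-O(1)$. Since $w\leq\pi^+x$, we get $d_0(w,\pi^+x)=O(1)$, and so $\df{x,\pi^+x,t}_0=O(1)$. Dually, there is a map $\pi^-$ with $\df{t,\pi^-y,y}_0=O(1)$.

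\step{Distant projections:} Let $\Lambda$ be a large integer. Assume that $u=\pi^+x$ and $v=\pi^-y$ are at tree distance at least $2\Lambda$. Choose $u',m,v'$ in this order on $[u,v]$, at consecutive tree distances $\Lambda$. By (T1) and the previous step,
\begin{equation}\label{Aligned}
\df{x,u',m}_0=O(1),\qquad\df{m,v',y}_0=O(1).
\end{equation}
Set $k=d_0(u',m)+d_0(m,v')=O(\Lambda)$. We claim that $\df{x,m,y}_0<k$.

Suppose not. Choose lifts $x\leq u'\leq m\leq v'\leq y$, each being the lowest one above the previous one. Then $x\leq z^{-k}y$ and $z^{-k}v'\leq u'$. The element $w=x\vee z^{-k}v'$ therefore satisfies
\[x\leq w\leq u',\qquad z^{-k}v'\leq w\leq z^{-k}y.\]
Let $\eta$ be a path from $z^{-k}v'$ to $u'$ through $w$. Its cost is at most $k$, so it has $O(\Lambda)$ arrows. Each vertex $p$ of $\eta$ satisfies $\df{x,p,u'}_0=0$ or $\df{v',p,y}_0=0$. By \eqref{Aligned}, it follows that
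\[\rho_0(p,m)\geq\rho_0(u',m)-O(1)\quad\text{or}\quad\rho_0(m,p)\geq\rho_0(m,v')-O(1).\]
So $\eta$ avoids the ball of radius $c\Lambda$ around $m$, for a uniform $c>0$.

In the graph $X_0$, give weight $1$ to the edges of $\eta$ and weight $M$ to all others. An edge path of least weight from $v'$ to $u'$ is an $M$-quasi-geodesic with $O(\Lambda/M)$ edges outside $\eta$. For a large $M$ independent of $\Lambda$, it avoids the ball of radius $c\Lambda/2$ around $m$. This contradicts (T1) if $\Lambda$ is large, and proves the claim.

\step{Conclusion:} Fix such a $\Lambda$. Whenever $u,v$ are at tree distance at least $2\Lambda$, we get
\[\rho_0(x,y)\geq\rho_0(x,m)+\rho_0(m,y)-O(1)\geq\rho_0(x,u)+\rho_0(u,v)+\rho_0(v,y)-O(1).\]
Taking $y=x$ shows that $d_0(\pi^+x,\pi^-x)=O(1)$ for all $x$. So $\pi=\pi^+$ is suitable.
\end{proof}

The map $\pi$ moves the points of $T$ by at most $C$, by (i), and it is coarsely Lipschitz, by (ii). Both properties of the lemma are $G$-invariant, so they hold for the projection $g\pi g^{-1}$ onto a translate $gT$. Part (ii) below is a form of Behrstock's inequality.

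\begin{lemma}\label{Behrstock}
There is $C'$ such that the following holds. Let $T',T''$ be translates of subtrees of $T_0$, with projections $\pi',\pi''$.\\
(i) If $d_0(\pi'x,\pi'y)\geq C'$, every path of $P_0$ from $x$ to $y$ of cost at most $\rho_0(x,y)+K$ passes within $K+C'$ of $\pi'x$ and of $\pi'y$.\\
(ii) If $d_0(\pi'x,\pi'(T''))\geq C'$, then $d_0(\pi''x,\pi''(T'))=O(1)$.
\end{lemma}

\begin{proof}
(i) Let $m$ be the first vertex of the path with $d_0(\pi'x,\pi'm)\geq C$. This distance is $O(1)$, so $d_0(\pi'm,\pi'y)\geq C$ if $C'$ is large. Applying Lemma \ref{Projection} (ii) twice gives
\[\rho_0(x,y)+K\geq\rho_0(x,m)+\rho_0(m,y)\geq\rho_0(x,y)+d_0(m,\pi'm)-2C.\]
So $m$ is within $K+O(1)$ of $\pi'x$. The argument for $\pi'y$ is symmetric.

(ii) By (i), a tight path from $x$ to $\pi''x$ has a vertex $m$ within $C'$ of $T'$. Applying Lemma \ref{Projection} (i) twice gives
\begin{align*}
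\rho_0(x,\pi''x)&=\rho_0(x,m)+\rho_0(m,\pi''x)\geq\rho_0(x,\pi''m)+\rho_0(\pi''m,\pi''x)-C\\
&\geq\rho_0(x,\pi''x)+d_0(\pi''x,\pi''m)-2C.
\end{align*}
Thus $\pi''x$ is within $2C$ of $\pi''m$, which is within $O(1)$ of $\pi''(T')$.
\end{proof}

\subsection{Adding shortcuts}
Let $n$ be a large integer. The constants in $O(\cdot)$ do not depend on $n$. For $1\leq i\leq r$, set
\[a_i=\alpha_i\,\gamma\,\alpha_i\,\beta\,\alpha_i\,\beta^2\,\alpha_i\cdots\beta^n\,\alpha_i.\]
Let $\lambda\sim n^2/2$ be the length of these words and set $N=\lfloor n^{3/2}\rfloor$, so that $n=o(N)$ and $N=o(\lambda)$. The words $a_i^{\pm1}$ begin with distinct letters. So the $a_i$ are a basis of a free group, and the translates of the segments $[1,a_i]$ by this group form a subtree $T\subset T_0$ which subdivides its Cayley tree. Let $\pi$ be the projection onto $T$.

We multiply each $a_i\in G$ by a power of $z$ so that $0<\varphi(a_i)<1$. By Lemma \ref{FirstModel} (ii), this is possible and the numbers $\varphi(a_i)$ lie in a finite set independent of $n$. Set $F=\langle a_1,\dots,a_r\rangle\times\langle z\rangle$.

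\begin{lemma}\label{Small}
For $g\in G\setminus F$, the set $\pi(gT)$ has diameter $O(n)$.
\end{lemma}

\begin{proof}
Let $x,y\in gT$ with $d_0(\pi x,\pi y)\geq C'$. A tight path from $x$ to $y$ stays within $O(1)$ of $gT$ by (T1). By Lemma \ref{Behrstock} (i), the points $\pi x$ and $\pi y$ are thus within $O(1)$ of $gT$. If $g\notin F_0\times\langle z\rangle$, we conclude by (T2).

Otherwise, the segment $[\pi x,\pi y]$ lies in $T\cap gT$ except for $O(1)$ vertices. Every segment of $T$ of length $4n+8$ contains a subsegment labelled $(\alpha_i\beta^k\alpha_i)^{\pm1}$ with $k\geq1$, or $(\alpha_i\gamma\alpha_i)^{\pm1}$. Two subsegments of $T$ with the same such label differ by an element of $F$. Since $g\notin F$, the intersection $T\cap gT$ has diameter $O(n)$.
\end{proof}

We now attach a shortcut along each translate of $T$. This is in the spirit of Farb's coned-off graphs and of the counting functions of Epstein--Fujiwara and Bestvina--Fujiwara. Let $Y$ be the free $F$-set on $q,q_1,\dots,q_r$, with arrows
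\[fq\to fa_iq\to fq_i\to zfq\qquad(f\in F,\ 1\leq i\leq r)\]
and heights $h(fq)=\varphi(f)$ and $h(fq_i)=\varphi(f)+(1+\varphi(a_i))/2$. The graph $\bar Y=Y/\langle z\rangle$ is a $2r$-regular tree in which each edge has been completed to a triangle by a new vertex.

Let $\sigma(q)\subset T$ be the ball of radius $\lambda/3$ around $1$ for the tree metric. Let $\sigma(q_i)$ be the middle third of $[1,a_i]$, and set $\sigma(fy)=f\sigma(y)$. These finite sets cover $T$. For $y\in Y$ and $x\in P_0$ lying over $\sigma(y)$, add a \emph{cone arrow}
\[x\to y\ \text{ if }h(y)-h(x)\in[N,N+1),\qquad y\to x\ \text{ if }h(x)-h(y)\in[N,N+1).\]
This rule is $F$-invariant by Lemma \ref{FirstModel}.

\begin{definition}
Let $P=P_0\sqcup(G\times_FY)$. Its arrows are those of $P_0$ and the $G$-translates of the arrows above. Choose representatives $g$ of $G/F$, including $1$, and set $h(gy)=\varphi(g)+h(y)$ for these $g$ and $y\in Y$.
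\end{definition}

The arrows of $gY$ have the same costs as those of $Y$, and all cone arrows have cost $N+O(1)$. So $P$, ordered by its arrows, is a model for large $n$. From now on, $X$, $\rho$, $d$ and $\df{\cdot,\cdot,\cdot}$ refer to $P$. For $y,y'$ in the same translate of $Y$, travelling inside this translate gives
\begin{equation}\label{Fast}
\rho(y,y')=O\big(1+d_0(t,t')/\lambda\big)\qquad\text{for }t\in\sigma(y),\ t'\in\sigma(y').
\end{equation}

\begin{notation}
For $x\in X$, set $x^\circ=x$ if $x\in X_0$, and fix a point $x^\circ\in\sigma(x)$ otherwise. Consider a tight path of $P$ from $x$ to $y$. Its \emph{runs} are its maximal subpaths outside $P_0$. They lie, in order, in translates $Y_1,\dots,Y_k$ of $Y$. Let $T_j$ be the corresponding translates of $T$ and $\pi_j$ their projections. Let $u_j,v_j\in T_j$ be the vertices just before and just after the $j$-th run. If the path starts or ends in a run, we take $u_1=x^\circ$ or $v_k=y^\circ$. Finally, set $v_0=x^\circ$ and $u_{k+1}=y^\circ$.
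\end{notation}

\begin{lemma}\label{Runs}
For $n$ large enough, every tight path of $P$ satisfies:\\
(i) The $Y_j$ are pairwise distinct, $d_0(\pi_jx^\circ,u_j)=O(n)$ and $d_0(\pi_jy^\circ,v_j)=O(n)$.\\
(ii) If the $j$-th run contains no endpoint of the path, then $d_0(u_j,v_j)\geq N$.\\
(iii) If the path avoids $Y$, then $d_0(\pi x^\circ,\pi y^\circ)=O(N)$.
\end{lemma}

\begin{proof}
Point (ii) holds because $d_0(u_j,v_j)\geq\rho(u_j,v_j)\geq2N-O(1)$.

\step{Proof of (i):} We first show that
\begin{equation}\label{Entry}
d_0(\pi_jv_{j-1},u_j)=O(1),\qquad d_0(\pi_ju_{j+1},v_j)=O(1).
\end{equation}
By symmetry we treat the first estimate, which is clear if the path starts in the $j$-th run. Otherwise, set $s=\pi_jv_{j-1}$. By Lemma \ref{Projection} (i), the subpath from $v_{j-1}$ to the first vertex of the run costs at least $\rho_0(v_{j-1},s)+\rho_0(s,u_j)+N-O(1)$. By \eqref{Fast}, entering $Y_j$ from $s$ instead costs at most $\rho_0(v_{j-1},s)+N+O(1+d_0(s,u_j)/\lambda)$. Tightness gives \eqref{Entry}.

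Next, if $i<j$ and $Y_i=Y_j$, then $d_0(v_i,u_j)>N$. Otherwise, by \eqref{Fast}, staying in $Y_i$ between the two runs would cost $O(1)$ instead of at least $2N-O(1)$. Together with \eqref{Entry}, this shows that $Y_{j-1}\neq Y_j$.

We prove $d_0(\pi_jx^\circ,u_j)=O(n)$ by induction on $j$, the case $j=1$ being \eqref{Entry}. Let $j\geq2$. By \eqref{Entry} and Lemma \ref{Small}, all of $\pi_j(T_{j-1})$ is within $O(n)$ of $u_j$, and all of $\pi_{j-1}(T_j)$ is within $O(n)$ of $v_{j-1}$. If the path starts in run $j-1$, then $x^\circ\in T_{j-1}$ and we are done. Otherwise, the induction hypothesis and (ii) give
\[d_0(\pi_{j-1}x^\circ,\pi_{j-1}(T_j))\geq N-O(n)\geq C'.\]
By Lemma \ref{Behrstock} (ii), $\pi_jx^\circ$ is within $O(1)$ of $\pi_j(T_{j-1})$, hence within $O(n)$ of $u_j$. The constant obtained does not depend on the one in the induction hypothesis, so the bound is uniform in $j$. The estimate for $y^\circ$ is symmetric.

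Finally, suppose that $Y_i=Y_j$ with $i<j$. Applying this estimate to the subpath starting at $v_i\in T_j$ gives $d_0(v_i,u_j)=O(n)$, which we have excluded.

\step{Proof of (iii):} For each $j$, one of $\pi x^\circ,\pi y^\circ$ is within $O(1)$ of $\pi(T_j)$. This is clear if the $j$-th run contains an endpoint. Otherwise, $\pi_jx^\circ$ and $\pi_jy^\circ$ are at distance at least $N-O(n)$. By Lemma \ref{Small}, one of them is far from $\pi_j(T)$, and Lemma \ref{Behrstock} (ii) applies.

So each of the points $v_0,u_1,v_1,\dots,u_{k+1}$ projects within $O(n)$ of $\pi x^\circ$ or of $\pi y^\circ$. It remains to see that consecutive points have projections $O(N)$ apart. For $u_j,v_j$, this follows from Lemma \ref{Small}. Set $s=\pi v_j$ and $s'=\pi u_{j+1}$, and assume $d_0(s,s')\geq C$. By Lemma \ref{Projection} (ii), the subpath from $v_j$ to $u_{j+1}$ costs at least
\[\rho_0(v_j,s)+\rho_0(s,s')+\rho_0(s',u_{j+1})-C.\]
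Going from $s$ to $s'$ through $Y$ costs at most $2N+O(1+d_0(s,s')/\lambda)$. Tightness gives $d_0(s,s')=O(N)$.
\end{proof}

\begin{lemma}\label{NewAB}
For $n$ large enough, the model $P$ satisfies (A) and (B).
\end{lemma}

\begin{proof}
In case (I), this is Lemma \ref{AB}. Assume (II). In this proof $n$ is fixed, and bounds may depend on it. The inclusion $X_0\subset X$ is a quasi-isometry and $d(x,x^\circ)$ is bounded. We claim:
\begin{itemize}
\item[$(*)$] If $o\in X_0$ and $\df{x^\circ,o,y^\circ}_0\leq K$, then some tight path of $P$ from $x$ to $y$ passes at a distance from $o$ which is bounded in terms of $K$.
\end{itemize}
Start from any tight path of $P$ from $x$ to $y$. Let $\eta$ be the concatenation of tight paths of $P_0$ from $x^\circ$ to $o$ and from $o$ to $y^\circ$. It passes close to every $u_j$ and $v_j$. Indeed, if $d_0(u_j,v_j)\geq N$, this follows from Lemmas \ref{Runs} (i) and \ref{Behrstock} (i). Otherwise, both points are within $N$ of $x^\circ$ or $y^\circ$, by Lemma \ref{Runs} (ii).

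Hence two consecutive terms $s,s'$ of the list $v_0,u_1,v_1,\dots,u_{k+1}$ are close to vertices of $\eta$ lying respectively before and after $o$. So $\df{s,o,s'}_0$ is bounded. If $s=s'$, then $o$ is close to $s$ and we are done. If $(s,s')=(v_j,u_{j+1})$, condition (A) for $P_0$ lets us replace the subpath from $s$ to $s'$ by one of the same cost passing close to $o$. If $(s,s')=(u_j,v_j)$, then $o$ is close to the segment $[u_j,v_j]$ of $T_j$ by (T1). The sets $\sigma(w)$, for $w$ in the $j$-th run, go from $u_j$ to $v_j$ in the tree $T_j$ by bounded steps. So the run passes close to every point of this segment. This proves $(*)$.

To get (B), take the sequence given by (B) in $P_0$ from $x^\circ$ to $y^\circ$, and add $x$ and $y$ at its ends. By $(*)$, its terms have the required property in $P$.

To get (A), assume $\df{x,o,y}\leq K$. Let $m$ be given by Lemma \ref{AB} (ii) for $x^\circ,o^\circ,y^\circ$ in $P_0$. By $(*)$, the numbers $\df{x,m,o}$ and $\df{o,m,y}$ are bounded. By \eqref{Identity}, $d(o,m)$ is bounded in terms of $K$. So is $d_0(o^\circ,m)=\df{x^\circ,o^\circ,y^\circ}_0$, and $(*)$ concludes.
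\end{proof}

By Proposition \ref{Completion}, $\widehat P$ is a $(G,z)$-lattice. Its germ contains the loops $[q:a_iq]$, and $\overline{[q:a_iq]}=[q:za_i^{-1}q]$.

\begin{lemma}\label{LoopsSparse}
For $n$ large enough, the loops $[q:a_iq]$, $1\leq i\leq r$, form a sparse set.
\end{lemma}

\begin{proof}
For $B\subset\bar Y$, write $\sigma(B)=\bigcup_{w\in B}\sigma(w)$. For $x\in X$, let $\theta_B(x)$ be the minimum of $\lambda/3$ and of the tree distance from $\pi x^\circ$ to $\sigma(B)$. Let $B'\subset \bar Y$ be such that $\sigma(B')$ is at tree distance at least $\lambda/3$ from $\sigma(B)$. Up to $O(1)$, the function $\theta_B$ equals $0$ on $B$ and $\lambda/3$ on $B'$. By Lemma \ref{Runs}, a tight path from $x$ to $y$ has at most one run in $Y$, and
\begin{equation}\label{Theta}
\theta_B(x)-\theta_B(y)=O(N)\quad\text{if this run is absent, or lies in $B$, or lies in $B'$.}
\end{equation}

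\step{The loops are far apart:} The graph $\bar Y\setminus\{q\}$ has $2r$ components, each containing one of the vertices $a_i^{\pm1}q$. Let $B$ be one component and $B'$ the union of the others.

For each $p$ in the open interval $(q,zq)$ of $\widehat P$, choose $x_p,y_p\in P$ with
\[x_p\leq p\leq y_p,\qquad x_p\not\leq q,\qquad zq\not\leq y_p,\]
taking $x_p=p$ if $p\in P$. Let $p\leq p'$ in this interval, and let $x$ be $x_p$ or $x_{p'}$. Then $x\leq y_{p'}$, and no $z^kq$ lies in $[x,y_{p'}]$. So a tight path from $x$ to $y_{p'}$ avoids $q\in\bar Y$, and \eqref{Theta} applies. We get $\theta_B(x_p)-\theta_B(x_{p'})=O(N)$.

Since $N=o(\lambda)$, the $2r$ elements $a_iq$ and $za_i^{-1}q$ are pairwise at distance at least $4$ in the link, for large $n$.

\step{The loops are atoms:} Remove from $\bar Y$ the three edges of the triangle $q,a_iq,q_i$. Three components remain: $B\ni q$, $B'\ni a_iq$ and $\{q_i\}$. The sets $\sigma(B)$ and $\sigma(B')$ are at tree distance at least $\lambda/3$. The lifts of the vertices of the triangle form a chain $D$ of $P$, in which $q$ and $a_iq$ are consecutive.

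Suppose that $q<p<a_iq$ in $\widehat P$. Choose $x,y\in P$ with $x\leq p\leq y$, $x\not\leq q$ and $a_iq\not\leq y$. Then
\[D\cap[x,a_iq]=\{a_iq\},\qquad D\cap[q,y]=\{q\},\qquad D\cap[x,y]=\emptyset.\]
So \eqref{Theta} applies to tight paths from $x$ to $a_iq$, from $q$ to $y$ and from $x$ to $y$. It gives $\theta_B(a_iq)-\theta_B(q)=O(N)$, that is, $\lambda=O(N)$. This fails for large $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{General}]
Take $n$ large. The germ of $\widehat P$ has group $G$ by Lemma \ref{GroupOfLattice}, and it has a sparse set of size $r$ by Lemma \ref{LoopsSparse}. Theorem \ref{Sparse} concludes.
\end{proof}

\section{Central extensions, braid groups and 3-manifold groups}\label{SecAppl}

\subsection{Central extensions and braid groups}\label{SecProofs}
Weakly Garside groups are torsion-free, since a finite subgroup fixes the meet of any of its orbits. So Theorem \ref{MainWeak} is case (II) of Theorem \ref{General}.

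\begin{proof}[Proof of Theorem \ref{MainHyp}]
Garside groups are torsion-free. Conversely, let $G$ be a torsion-free central extension of a hyperbolic group by $\Z$. If the quotient is non-elementary, Theorem \ref{General} applies. Otherwise, $G$ is virtually $\Z$ or virtually $\Z^2$. Being torsion-free, it is $\Z$, $\Z^2$ or the Klein bottle group $\langle a,b\mid a^2=b^2\rangle$. These three groups are Garside (see for instance \cite{Pic}).
\end{proof}

\begin{proof}[Proof of Corollary \ref{Braids}]
Let $G$ have finite index in an irreducible spherical Artin group $A$. We may assume that $A\not\cong\Z$. Then $Z(A)$ is infinite cyclic and $A/Z(A)$ is acylindrically hyperbolic \cite{CW1}. So is its finite index subgroup $G/(G\cap Z(A))$. As $A$ is a homogeneous Garside group, $G$ is homogeneous weakly Garside, with lattice $A$. Theorem \ref{MainWeak} applies.

For $d\geq2$, the group $B(de,e,n)$ has finite index in the Artin group of type $B_n$ \cite{BMR}. Apart from $G_{31}$, the other irreducible complex reflection groups are well-generated or have rank two. Their braid groups are known to be Garside, see \cite{BesK} and \cite{Hal} respectively.
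\end{proof}

\subsection{The classification for 3-manifolds}\label{Sec3M}
We begin with flat manifolds. The following obstruction is analogous to Hoda's obstruction for crystallographic Helly groups \cite{Hoda}.

\begin{lemma}\label{Rays}
Let $G$ be a Garside group and let $A\cong\Z^k$ be a normal subgroup of finite index. There is a basis of $V=A\otimes\R$ whose $k$ positive rays are permuted by the conjugation action of $G$.
\end{lemma}

\begin{proof}
Order $G$ by left divisibility, and let $z\in A$ be a central positive power of $\Delta$. The function $\nu(g)=\min\{j\mid g\leq z^j\}$ is subadditive, satisfies $\nu(gz)=\nu(g)+1$, and $\max(\nu(g),\nu(g^{-1}))$ is comparable to the word length. So $\nu_\infty(a)=\lim_m\nu(a^m)/m\leq\nu(a)$ extends to a $G$-invariant sublinear function on $V$, and $\max(\nu_\infty(v),\nu_\infty(-v))$ is a norm. Write $u\preceq v$ if $\nu_\infty(u-v)\leq0$. This is a $G$-invariant order on $V$ defined by a closed convex cone, and the unit ball of the norm is the interval $[-z,z]$.

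We claim that $(V,\preceq)$ is a lattice. Let $u,v\in A$. There are $K$ and $w_m\in A$ with
\[z^{-K}w_m\leq u^m\vee v^m\leq z^Kw_m\qquad\text{for all }m\geq1.\]
The vectors $w_m/m$ are bounded. Let $w$ be a limit point along $m=j!$. The second inequality gives $u,v\preceq w$. Let $t$ be a rational vector with $\nu_\infty(u-t)<0$ and $\nu_\infty(v-t)<0$. For large $m=j!$, the element $mt\in A$ is above $u^m$ and $v^m$, hence above $z^{-K}w_m$. So $w\preceq t$. Every upper bound of $u,v$ is a limit of such vectors $t$, so $w$ is their join. By scaling, rational vectors have joins. Joins are $1$-Lipschitz because the unit ball is $[-z,z]$, and the claim follows by continuity.

By Yudin's theorem \cite[Chapter 3]{AT}, a closed cone defining a lattice order on a finite-dimensional space is spanned by a basis. The group $G$ permutes its extremal rays.
\end{proof}

\begin{table}[hbt]
\centering
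\renewcommand{\arraystretch}{1.2}
\begin{tabular}{|l|l|c|}
\hline
Type & Holonomy group & Garside\\
\hline
$\mathcal G_1$ & trivial & yes\\
$\mathcal B_1,\mathcal B_2$ & generated by a reflection & yes\\
$\mathcal G_3$ & generated by a rotation of order $3$ & yes\\
$\mathcal G_2,\mathcal G_4,\mathcal G_5$ & generated by a rotation of order $2$, $4$, $6$ & no\\
$\mathcal G_6,\mathcal B_3,\mathcal B_4$ & $(\Z/2)^2$ & no\\
\hline
\end{tabular}
\medskip
\caption{The groups of the ten closed flat $3$-manifolds \cite{Wolf}. Only $\mathcal G_6$ has a trivial center.}\label{Flat}
\end{table}

\begin{proposition}\label{FlatGarside}
The last column of Table \ref{Flat} is correct.
\end{proposition}

\begin{proof}
If the group is Garside, its holonomy group permutes the three rays of Lemma \ref{Rays}. It does so faithfully, since a positive diagonal matrix of finite order is trivial. So it embeds in $S_3$, and its involutions have trace $1$, hence are reflections. This excludes the last two rows.

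Conversely, let $\tau$ be a permutation of the coordinates of $\Z^3$ and let $\mu\colon\Z^3\to\Z$ be a $\tau$-invariant linear form. The maps $x\mapsto v+\tau^{\mu(v)}x$, for $v\in\Z^3$, form a group $G$ which acts simply transitively on $\Z^3$. With the product order, $\Z^3$ is a $(G,z)$-lattice, where $z$ is the translation by $(6,6,6)$. So $G$ is Garside by Proposition \ref{OneObject} and Lemma \ref{GroupOfLattice}. In particular it is torsion-free, hence a flat manifold group. Take for $(\tau,\mu)$ the four pairs
\[(\mathrm{id},0),\qquad((1\,2),v_1+v_2),\qquad((1\,2),v_3),\qquad((1\,2\,3),v_1+v_2+v_3).\]
The first and last give $\mathcal G_1$ and $\mathcal G_3$. For the other two, the holonomy is generated by a reflection and the abelianisations are $\Z^2\times\Z/2$ and $\Z^2$. So they give $\mathcal B_1$ and $\mathcal B_2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main3M}]
Assume that $G$ is Garside. Then (i) holds. The group $G$ is biautomatic \cite{Deh}, so its polycyclic subgroups are virtually abelian \cite{GS}. This excludes closed Nil manifolds, and Proposition \ref{FlatGarside} gives the rest of (ii).

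Conversely, assume (i) and (ii), and let $z\neq1$ be central. By Scott's core theorem \cite{Scott}, $G$ is the group of a compact $3$-manifold. Let $G^+$ be the orientation-preserving subgroup, which has index at most $2$. It contains $z^2$, so it is not a non-trivial free product. By the prime decomposition, it is either $\Z$, in which case $G\cong\Z$, or the group of a compact orientable irreducible $3$-manifold. Such a manifold is Seifert fibered as soon as its group has an infinite cyclic normal subgroup (\cite{CJ,Gab}, see also \cite{AFW}). The regular fiber generates an infinite cyclic normal subgroup $\langle f\rangle$ of $G^+$, and $Q=G^+/\langle f\rangle$ is the group of a compact $2$-orbifold. There are three cases.

$\bullet$ The group $Q$ is non-elementary hyperbolic. Its center is finite, so $z^k\in\langle f\rangle$ for some $k\geq1$. Then $G^+/\langle z^k\rangle$ maps onto $Q$ with finite kernel, and $G/\langle z^k\rangle$ is hyperbolic. Theorem \ref{MainHyp} applies.

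$\bullet$ The group $Q$ is finite or virtually $\Z$. Then $G$ is $\Z$, $\Z^2$ or the Klein bottle group, and it is Garside.

$\bullet$ The group $Q$ is virtually $\Z^2$. Then $G$ is torsion-free and virtually a central extension of $\Z^2$ by $\Z$. So it is the group of a closed flat or Nil manifold \cite{Dek}. By (i) and (ii), it has type $\mathcal G_1$, $\mathcal G_3$, $\mathcal B_1$ or $\mathcal B_2$, and Proposition \ref{FlatGarside} applies.
\end{proof}

\end{document}
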